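\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Infinitely many exotic 2-knots in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite families of smooth 2-spheres in the standard $S^4$ that are topologically isotopic and pairwise smoothly inequivalent. The 3-, 4- and 5-twist-spun trefoils, and their connected sums with arbitrary 2-knots, belong to such families. The members of a family remain distinct after connected sum with any topologically unknotted spheres. We also show that $S^1\times Y$ and $Y\times[0,1]$ have infinitely many smooth structures whenever $Y$ is a closed orientable 3-manifold whose fundamental group has an element of order four. These remain distinct after connected sum with any homotopy 4-spheres.
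\end{abstract}

\maketitle

\section{Introduction}

A family of smooth surfaces in a 4-manifold is \emph{exotic} if its members are topologically ambient isotopic but no diffeomorphism of the 4-manifold carries one to another. Torres \cite{Tor} constructed infinite exotic families of 2-spheres in $2\CP^2\#4\overline{\CP}{}^2$ whose complements have finite cyclic fundamental group. He also constructed topologically equivalent, smoothly inequivalent families with binary icosahedral group. His spheres come from exotic closed 4-manifolds with $b_2>0$, so the ambient manifold must have second homology. This paper treats the basic case of the problem: \emph{2-knots}, that is, smooth 2-spheres in $S^4$.

\subsection*{Previous results}
Infinite exotic families of \emph{nonorientable} surfaces in $S^4$ go back to Finashin, Kreck and Viro \cite{FKV}. Miyazawa \cite{Miy} found such families of projective planes, using a degree invariant from real Seiberg--Witten theory; see \cite{Bar,Sat} for extensions. He also found infinitely many smoothly inequivalent spheres in $\CP^2$ with group $\Z/2$, and these are topologically isotopic by \cite{CO}. Both of his constructions use a meridian of order two. The meridian of an orientable surface in $S^4$ has infinite order.

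For orientable surfaces in $S^4$, the smooth unknotting problem was still recorded as open in March 2026 \cite{CG}. Two recent preprints of OpenAI announce exotic 4-spheres \cite{OA1} and a smoothly knotted 2-sphere with infinite cyclic group \cite{OA2}. We know these preprints only through papers citing them, such as \cite{Cond,Nonor}. We do not use them, and we do not claim the first exotic pair of 2-knots.

\subsection*{New results}
We obtain infinite families, in prescribed classical knot types. We also prove that connected sums with exotic unknots or exotic 4-spheres cannot account for them. Diffeomorphisms are allowed to reverse orientation.

\begin{mainthm}\label{A}
Let $K\subset S^4$ be a 2-knot of one of the following kinds.
\begin{itemize}
\item[(i)] The commutator subgroup of its group is finite and has an element of order $4$.
\item[(ii)] It is the connected sum of an arbitrary 2-knot with the $k$-twist-spun trefoil, where $k=3$, $4$ or $5$.
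\end{itemize}
Then there are smooth 2-knots $K=K_0,K_1,K_2,\dots$ in the standard $S^4$ with these properties.
\begin{enumerate}
\item They are all topologically ambient isotopic.
\item No two have diffeomorphic exteriors. More strongly, let $Q,Q'$ be smooth 2-spheres in smooth homotopy 4-spheres, each with infinite cyclic knot group. If $r\ne r'$, then the exteriors of $K_r\#Q$ and $K_{r'}\#Q'$ are not diffeomorphic.
\item Surgery on them gives homeomorphic, pairwise nondiffeomorphic manifolds with the integral homology of $S^1\times S^3$.
\end{enumerate}
\end{mainthm}

For example, the 5-twist-spun trefoil, whose group is the product of $\Z$ and the binary icosahedral group, has infinitely many exotic copies.

\begin{mainthm}\label{B}
Let $Y$ be a closed connected orientable 3-manifold such that $\pi_1Y$ has an element of order $4$. There are smooth manifolds $W_0,W_1,\dots$, each homeomorphic to $W_0=Y\times[0,1]$ relative to the boundary, such that
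\[
W_r\#\Sigma\not\cong W_{r'}\#\Sigma'
\]
whenever $r\neq r'$ and $\Sigma,\Sigma'$ are smooth homotopy 4-spheres. The same non-diffeomorphism statement holds for the smoothings of $S^1\times Y$ obtained by identifying the two ends of $W_r$.
\end{mainthm}

Thus the Hopf surfaces $S^1\times L(4,1)$ and $S^1\times\Sigma(2,3,5)$ have infinitely many smooth structures. Also, the smooth $s$-cobordism theorem for cobordisms between 3-manifolds fails, even for topological products and even modulo homotopy spheres. For comparison, Cappell and Shaneson \cite{CS} found topologically nontrivial 4-dimensional $s$-cobordisms, and Akbulut \cite{Akb} showed that one of their smooth candidates is a product. To our knowledge, Theorems \ref{A} and \ref{B} are new even without the clauses about connected sums.

Both theorems come from one 2-knot.

\begin{mainthm}\label{C}
There is a smooth 2-knot $J$ in the standard $S^4$ whose Miyazawa degree is $3$ and whose group becomes $\Z/4$ when the fourth power of a meridian is killed.
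\end{mainthm}

We replace a neighborhood of a loop of order four by the exterior of $J$. The condition on the group makes this operation topologically trivial. In a suitable finite cover, it multiplies the real Seiberg--Witten degree of a \emph{free} involution by at least $3$. Order four matters because a double cover of a spin manifold has the required real spin structure when its class lifts to $\Z/4$. The loop need not be a meridian, which lets us work with spheres in $S^4$.

\subsection*{Sources of ideas}
The plan of collapsing the group of a knot of nontrivial degree is Miyazawa's. Real Seiberg--Witten theory is due to Tian--Wang, Nakamura and Kato; see \cite{Miy,Bar}, and \cite{Nak} for free involutions. Satellites along torsion elements appear in \cite{Kan}. The construction of $J$ uses the twins of Montesinos \cite{Mon}, in the spirit of Plotnick \cite{Plo}. Our gluing argument adapts Bauer's rotation of necks \cite{Bau}; related formulas are in \cite{Miy,Bar,Sat}. Surgery theory is used in a similar way in \cite{KR}.

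\subsection*{Notation}
Put $U=S^1\times B^3$ and $S=\partial U=S^1\times S^2$. A \emph{tube} is a compact oriented 4-manifold $E$, with boundary identified with $S$, such that $S^1\times\mathrm{pt}\to E$ is an integral homology equivalence. Write $\overline E=E\cup_S-U$. The exterior $E_K$ of a 2-sphere $K$ in a homotopy 4-sphere is a tube, and $M(K)=\overline{E_K}$ is the result of surgery on $K$.

If $c$ is a framed loop in an oriented 4-manifold $X$, let $X(c,E)$ be obtained by replacing the neighborhood $U$ of $c$ with $E$. Since $U$ is a $K(\Z,1)$, the identity of $S$ extends to a homology equivalence $E\to U$. This gives a \emph{collapse map} $X(c,E)\to X$.

\section{The degree}

A \emph{real spin manifold} is a spin 4-manifold $X$, possibly disconnected, with an orientation-preserving involution $\iota$ and a lift $\hat\iota$ to the spin structure such that $\hat\iota^2=-1$. Let $H^*_-(X)$ be the $(-1)$-eigenspace of $\iota^*$ on real cohomology. A closed real spin manifold is \emph{admissible} if its signature is zero and $H^2_-(X)=0$.

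Let $X$ be admissible, with an invariant metric of scalar curvature $s$. If $j$ is the quaternionic structure on the spinor bundles, then $I=j\hat\iota$ is an antilinear involution. In this section and the next, spinors are $I$-invariant, and forms are imaginary and $\iota$-anti-invariant. Fix $p>4$. The Dirac operator $D\colon L^p_1\to L^p$ has real index $-\operatorname{sign}(X)/8=0$. Since $H^2_-(X)=0$, the operator $d^+$ has a bounded right inverse $\Gamma_0\colon L^p\to L^p_1$.

Let $q(\phi)$ be the self-dual form that acts on positive spinors as $(\phi\phi^*)_0$. Measure self-dual forms by their operator norm, so that
\[
|q(\phi)|=\tfrac12|\phi|^2,\qquad \langle q(\phi)\phi,\phi\rangle=\tfrac12|\phi|^4 .
\]

\emph{Tame data} consist of an invariant metric, an invariant smooth function $\chi\colon X\to[0,1]$, a bounded linear map $\Gamma\colon C^0(i\Lambda^+)\to L^p_1(i\Lambda^1)$, and numbers $\varepsilon\ge0$ and $R>0$, such that
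\begin{gather}
\|d^+\Gamma\eta-\chi\eta\|_\infty\le\varepsilon\|\eta\|_\infty\quad\text{for all }\eta,\label{T1}\\
s/2+(\chi-\varepsilon)R^2>0\quad\text{on }X.\label{T2}
\end{gather}
For example, $(\chi,\Gamma,\varepsilon)=(1,\Gamma_0,0)$ is tame for large $R$. Given tame data, put
\[
F(\phi)=D\phi+\Gamma(q(\phi))\cdot\phi .
\]

\begin{lemma}\label{bound}
If $F(\phi)=0$ and $\|\phi\|_\infty\le R$, then $\|\phi\|_\infty<R$.
\end{lemma}

\begin{proof}
Put $a=\Gamma(q(\phi))$ and $u=|\phi|^2$. Elliptic regularity gives $\phi\in L^p_2$. With $\Delta=d^*d$, the Weitzenb\"ock formula gives $\Delta u+\frac s2u+2\langle d^+a\cdot\phi,\phi\rangle\le0$. By \eqref{T1},
\begin{equation}\label{W}
\Delta u+(s/2+\chi u-\varepsilon R^2)\,u\le0 .
\end{equation}
By \eqref{T2}, there is a small $\tau>0$ such that $\Delta u<0$ almost everywhere on $\{u>R^2-\tau\}$. Integration against $(u-R^2+\tau)_+$ shows that this open set is empty.
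\end{proof}

Choose a bounded linear map $P\colon C^0\to L^p$ such that $D+P$ is invertible. Then
\[
(D+P)^{-1}F(\phi)=\phi+(D+P)^{-1}\big(\Gamma(q(\phi))\cdot\phi-P\phi\big)
\]
is a compact perturbation of the identity of $C^0$. Define $\delta(X)$ to be the absolute value of its Leray--Schauder degree on the ball of radius $R$.

This number is independent of the choices. Changing $P$ composes the map with an invertible linear compact perturbation of the identity, so it changes at most the sign. For a fixed metric and $R$, the conditions on $(\chi,\Gamma,\varepsilon)$ are convex, and if any triple is tame then so is $(1,\Gamma_0,0)$. For this last triple, every larger $R$ is also tame. Finally, one large $R$ works along any given path of metrics. In each case Lemma \ref{bound} and homotopy invariance apply.

Clearly $\delta$ is multiplicative under disjoint union of admissible manifolds. Replacing $\hat\iota$ by $-\hat\iota$ does not change it, as one sees by multiplying spinors by $i$.

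\begin{lemma}\label{basic}
The integer $\delta(X)$ is odd. It equals $1$ if $X$ has an invariant metric of positive scalar curvature, or if $X=X'\sqcup X'$ with $\iota$ exchanging the two copies.
\end{lemma}

\begin{proof}
The map $F$ is odd, so Borsuk's theorem gives the first claim. If $s>0$, the triple $(0,0,0)$ is tame, and $F=D$ is then linear and invertible.

In the last case, invariant spinors on $X$ are arbitrary spinors on $X'$. Choose $P$ complex linear. The map is then equivariant for scalar multiplication by $S^1$. Equivariant finite-dimensional approximation reduces its degree to that of an $S^1$-equivariant self-map of the unit sphere in $\mathbb C^n$, and every such map has degree $1$.
\end{proof}

The double branched cover $\Sigma_2(K)$ of a 2-knot is a $\Z/2$-homology sphere. Its unique spin structure makes it an admissible real spin manifold. Miyazawa's invariant $|\deg(K)|$ is the absolute degree of the real Seiberg--Witten map
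\[
(a,\phi)\longmapsto(d^+a-q(\phi),\;D\phi+a\cdot\phi),\qquad d^*a=0 .
\]
Here $d^+$ is invertible on $\ker d^*$; take $\Gamma_0$ to be its inverse. Substitute $a=b+\Gamma_0q(\phi)$, and then scale the term $b\cdot\phi$ to zero. This homotopy does not change the zero set and ends at $(d^+b,F(\phi))$. Hence $|\deg(K)|=\delta(\Sigma_2(K))$.

The following is the only gauge-theoretic computation that we quote.

\begin{theorem}[Miyazawa {\cite[\S4]{Miy}}]\label{miy}
The 2-twist spin of the pretzel knot $P(-2,3,7)$ has $|\deg|=3$.
\end{theorem}

Miyazawa proves this for the $k$-twist $\alpha$-roll spin whenever $k+2\alpha\equiv2\pmod4$. We use the case $(k,\alpha)=(2,0)$.

\section{Gluing along $S^1\times S^2$}

Let $\wt S\to S$ be either the connected or the trivial double cover, and let $\wt U\to U$ be its extension. Suppose a closed real spin manifold splits into invariant pieces as $X=A\cup_{\wt S}B$, with $\iota$ acting on $\wt S$ by the deck transformation. The spin structure and the lift extend uniquely over $\wt U$. We obtain closed real spin manifolds $\overline A=A\cup\wt U$ and $\overline B=\wt U\cup B$.

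\begin{proposition}\label{glue}
Suppose that $X$, $\overline A$ and $\overline B$ are admissible and that $H^1_-(B)\to H^1_-(\wt S)$ is onto. Then $\delta(X)=\delta(\overline A)\,\delta(\overline B)$.
\end{proposition}

\begin{proof}
Choose invariant metrics on $A$, $B$ and $\wt U$ with collars modeled on a standard product metric on $\wt S$, and with positive scalar curvature on $\wt U$. On $A\sqcup B$, choose $\chi$ equal to $1$ outside the collars and to $0$ near the boundary. Insert a neck $[-T,T]\times\wt S$ in each of
\[
X=A\cup B,\qquad O=\wt U\cup\wt U,\qquad \overline A=A\cup\wt U,\qquad \overline B=\wt U\cup B,
\]
with the first piece on the left. Extend $\chi$ by zero. Choose $R$, and then $\varepsilon,\kappa>0$, so that \eqref{T2} holds everywhere and $s/2-\varepsilon R^2\ge\kappa^2$ on the necks. These numbers, and the constants $C$ and $c$ below, do not depend on $T$.

If $\wt S$ is connected, then $H^1_-(\wt S)=0$, and we put $\alpha=0$. Otherwise let $\alpha$ be $\pm i\,d\theta$ on the two sheets, where $\theta$ is the $S^1$ coordinate. In both cases $\alpha$ is a closed form on the necks and on $\wt U$, and it spans $H^1_-(\wt S)$. By hypothesis it extends over $B$ as a closed form $\alpha_B$.

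\smallskip
\emph{Step 1: approximate right inverses.}
Given a continuous self-dual form $\eta$ on $A$, put $a=\Gamma_0(\chi\eta)$ on $\overline A$, and $\omega=da$. Since $\int\omega\wedge\omega=0$, we have $\|\omega\|_{L^2}\le C\|\eta\|_\infty$.

On the neck, $\omega$ is exact and anti-self-dual, hence harmonic. Its restrictions to the slices are exact 2-forms satisfying $\partial_t\omega_t=\pm d{*}\omega_t$. On exact 2-forms of $\wt S$, the operator $d*$ is self-adjoint with discrete spectrum not containing zero. Expansion in eigenforms and interior estimates therefore give
\[
\|\omega\|_{C^1(\Omega)}\le Ce^{-cT}\|\eta\|_\infty,\qquad \Omega=[-T/2-1,-T/2]\times\wt S,
\]
for some $c>0$. By Hodge theory on one slice and integration in $t$, the form $\omega|_\Omega$ has a primitive $b$, linear in $\omega$, with $\|b\|_\infty\le Ce^{-cT}\|\eta\|_\infty$. On $\Omega$, write
\[
a-b=\lambda(\eta)\alpha+df,
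\]
where $\lambda(\eta)\in\R$ and $f\in L^p_2$ are bounded linear functions of $\eta$. We need no bound on them that is uniform in $T$.

Let $\beta(t)$ be a cutoff equal to $1$ near the left end of $\Omega$ and to $0$ near its right end. Define
\[
\Gamma_A\eta=\begin{cases}a&\text{to the left of }\Omega,\\
\beta b+d(\beta f)+\lambda(\eta)\alpha&\text{on }\Omega,\\
\lambda(\eta)\alpha&\text{to the right of }\Omega.\end{cases}
\]
The error $d^+\Gamma_A\eta-\chi\eta$ equals $d^+(\beta b)$ on $\Omega$ and vanishes elsewhere. For large $T$, it is at most $\varepsilon\|\eta\|_\infty$.

Construct $\Gamma_B$ on $\overline B$ symmetrically. After subtracting a multiple of the closed form $\alpha_B$, we may assume that $\Gamma_B\eta$ vanishes to the left of $t=T/2$.

\smallskip
\emph{Step 2: common tame data.}
Cutting either $X\sqcup O$ or $\overline A\sqcup\overline B$ at $t=0$ gives the same four halves. For a form $\eta$ with restrictions $\eta_A$ and $\eta_B$, put
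\[
\Gamma\eta=\begin{cases}\Gamma_A\eta_A&\text{on the half containing }A,\\
\Gamma_B\eta_B+\lambda(\eta_A)\alpha_B&\text{on the half containing }B,\\
\lambda(\eta_A)\alpha&\text{on the other two halves.}\end{cases}
\]
All these forms equal $\lambda(\eta_A)\alpha$ where $|t|\le T/2$. They thus define tame data on both disjoint unions. Call the resulting maps $F$ and $F'$. Since $O$ has positive scalar curvature, their absolute degrees are $\delta(X)$ and $\delta(\overline A)\delta(\overline B)$.

\smallskip
\emph{Step 3: rotation.}
On the two necks, a spinor $\phi$ on $X\sqcup O$ is a pair $\Phi=(\phi_1,\phi_2)$. Let $\mathsf r(\phi_1,\phi_2)=(-\phi_2,\phi_1)$. Choose a smooth function $\psi(t)$ equal to $0$ for $t\le-1$ and to $\pi/2$ for $t\ge1$. The rotation $\Phi\mapsto e^{\psi\mathsf r}\Phi$ extends, by $\pm1$ on the four end pieces, to an isomorphism $V$ onto the spinors of $\overline A\sqcup\overline B$.

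The operator $\Gamma$ sees only $A\sqcup B$, we have $q(-\phi)=q(\phi)$, and both necks carry the same connection where $|t|\le1$. Therefore $F=F_0$ and $V^{-1}F'V=F_1$, where
\[
F_\sigma(\phi)=F(\phi)+\sigma\psi'(t)\,dt\cdot\mathsf r\Phi,\qquad0\le\sigma\le1 .
\]

Suppose $F_\sigma(\phi)=0$ and $\|\phi\|_\infty\le R$. Where $|t|<T/2$, the two entries of $e^{\sigma\psi\mathsf r}\Phi$ solve the Dirac equation for a flat connection. Where $|t|>1$, each $\phi_i$ satisfies \eqref{W}. So $u=|\phi_1|^2+|\phi_2|^2$ satisfies $\Delta u+\kappa^2u\le0$ on the whole neck. By the maximum principle,
\[
u\le 2R^2\cosh(\kappa t)/\cosh(\kappa T).
\]
For large $T$, this gives $u\le R^2/4$ where $|t|\le2$. Outside that region, the proof of Lemma \ref{bound} applies unchanged. Hence
\[
\|\phi\|':=\max\Big(\|\phi\|_\infty,\ \sup_{|t|\le1}|\Phi|\Big)<R .
\]
The same estimate holds for zeros of $F'$. By excision, both degrees can be computed on the open $R$-balls of the norm $\|\cdot\|'$, and $V$ preserves this norm. The homotopy $F_\sigma$ has no zero on the boundary of this ball. So the degrees agree up to sign.
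\end{proof}

We now specialize to free involutions. Let $N$ be a closed connected oriented 4-manifold. For $w\in H^1(N;\Z/2)$, let $N_w$ be the associated double cover, so that $H^*_-(N_w)=H^*(N;\R_w)$. Call $(N,w)$ \emph{admissible} if $N_w$, with its deck transformation, has an admissible real spin structure. In that case let $\delta(N,w)$ be the maximum of $\delta$ over the finitely many such structures. Otherwise put $\delta(N,w)=0$.

\begin{lemma}\label{exist}
Suppose that $N$ is spin with signature zero, that $H^2(N;\R_w)=0$, and that $w$ lifts to a homomorphism $\pi_1N\to\Z/4$. Then $(N,w)$ is admissible.
\end{lemma}

\begin{proof}
Pull a spin structure back to the $\Z/4$-cover. The deck generator $g$ acts on it with $g^4=1$. The quotient by $-g^2$ is a spin structure on $N_w$, and $g$ descends to a lift whose square is $-1$.
\end{proof}

Let $E$ be a tube. The pair $(E,S^1)$ is acyclic over $\mathbb F_l$ for every prime $l$. The module $\mathbb F_l[\Z/l^n]$ has a filtration with trivial quotients, so the pair is acyclic with these coefficients too. Hence
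\begin{equation}\label{pp}
\text{the $l^n$-fold cyclic cover of $E$ is a homology circle over $\mathbb F_l$ and over $\R$.}
\end{equation}
By Lemma \ref{exist}, $(\overline E,w)$ is admissible for the nonzero class $w$. Put $\delta(E)=\delta(\overline E,w)$, an odd positive integer. The manifold $\overline E_w$ has two spin structures, and on the one pulled back from $\overline E$ both lifts have square $+1$. So its real spin structure is unique up to the sign of the lift.

\begin{proposition}\label{tube}
Let $c\subset N$ be a framed loop and $E$ a tube. Identify classes $w$ by the collapse map. Then
\[
\delta(N(c,E),w)=\begin{cases}\delta(N,w)\,\delta(E)&\text{if }w(c)\ne0,\\ \delta(N,w)&\text{if }w(c)=0.\end{cases}
\]
In particular, $\delta(N\#\Sigma,w)=\delta(N,w)$ for every homotopy 4-sphere $\Sigma$. Moreover, $|\deg(K)|=\delta(E_K)$ for every 2-knot $K$.
\end{proposition}

\begin{proof}
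The collapse map preserves the signature. By \eqref{pp} and Mayer--Vietoris, it also preserves cohomology with coefficients in $\R_w$. Let $B$ be the induced double cover of $E$. With $\Z/2$ coefficients, $H^2(B)=0$, and restriction to $\partial B$ is bijective on $H^0$ and $H^1$. So every spin structure and lift on $\partial B$ extends uniquely over $B$, as it does over $\wt U$. The real spin structures on the two closed double covers therefore correspond bijectively.

Apply Proposition \ref{glue} to each of them. The factor $\delta(\overline B)$ is $\delta(E)$ if $w(c)\neq0$. It is $1$ if $w(c)=0$, by Lemma \ref{basic}. For connected sums, take $c$ null-homotopic and $E=U\#\Sigma$.

For the last claim, split $\Sigma_2(K)$ into the double cover $A$ of $E_K$ and $B=D^2\times S^2$. Then $\overline B$ is $S^4$ with a linear involution, so $\delta(\overline B)=1$.
\end{proof}

Thus the degree of a 2-knot depends only on its surgery manifold.

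\section{The knot $J$: proof of Theorem \ref{C}}

We find another 2-knot in $S^4$ with the same surgery manifold as the knot in Theorem \ref{miy}.

\subsection*{Step 1: two mapping tori}
Let $T_0$ be the genus one surface with one boundary component. View it as the double cover of a disk branched at three points, with deck involution $h$. The braid generators $\sigma_1,\sigma_2$ lift to Dehn twists that commute with $h$ and are the identity near $\partial T_0$. There is a basis $a,b$ of $\pi_1T_0$, based on the boundary, in which $\ell=[\partial T_0]=aba^{-1}b^{-1}$ and
\[
\sigma_1\colon(a,b)\mapsto(ab,b),\qquad\sigma_2^{-1}\colon(a,b)\mapsto(a,ba).
\]
The lift $\varphi$ of $\sigma_1\sigma_2^{-1}$ therefore satisfies
\begin{equation}\label{mono}
\varphi_*(a)=ab,\qquad\varphi_*(b)=bab .
\end{equation}

Let $C$ be the mapping torus of $\varphi$; it is the figure-eight knot exterior. Let $y\colon C\to\R/\Z$ be the projection. Give $\partial C=\partial T_0\times\R/\Z$ coordinates $(x,y)\in\R^2/\Z^2$, with coordinate circles $\ell$ and $m$. The involution $h$ acts on $C$, preserves $y$, and acts on $\partial C$ by $x\mapsto x+\frac12$.

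Let $Y_n$ be the Dehn filling of $C$ along $m+n\ell$. The involution $h$ extends over the new solid torus as a free rotation along its core. The quotient $C/h$ is a solid torus containing the closed braid $\sigma_1\sigma_2^{-1}$. Its meridian $\ell'$ is doubly covered by $\ell$, and the quotient filling has slope $m+2n\ell'$. So $Y_n/h=S^3$, and the branch set is the closure of $\sigma_1\sigma_2^{-1}$ with $\pm2n$ full twists added.

For $n=0$, the branch set is the unknot. For $n=1$, it is $P(-2,3,7)$ up to mirror image. To check this, recall that this pretzel knot is the closure of $\sigma_1^3\sigma_2\sigma_1^7\sigma_2$. That braid and the two braids $(\sigma_1\sigma_2)^6\sigma_1^{\pm1}\sigma_2^{\mp1}$ all have exponent sum $12$ and have trace $3$ in $SL_2(\Z)$. The matrices of trace $3$ form one conjugacy class, and the kernel of $B_3\to SL_2(\Z)$ is generated by $(\sigma_1\sigma_2)^6$. So the three braids are conjugate.

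Let $M_n$ be the mapping torus of $h$ on $Y_n$. Then $M_0\cong S^1\times S^3$. By Zeeman's theorem \cite{Zee}, surgery on the $k$-twist spin of a classical knot gives the mapping torus of the deck generator of its $k$-fold cyclic branched cover. So $M_1$ is the surgery manifold of the knot in Theorem \ref{miy}. Since $h=h^{-1}$, it has an orientation-reversing diffeomorphism. Proposition \ref{tube} now gives
\begin{equation}\label{three}
\delta(M_1,w)=3\quad\text{for $w\ne0$ and either orientation.}
\end{equation}

\subsection*{Step 2: another description of $M_1$}
Let
\[
Z=(C\times\R)/\big((z,t)\sim(h(z),t+1)\big).
\]
In the coordinates $(x,y,t)$, its boundary is the quotient of $\R^3$ by the lattice with basis
\[
\ell=(1,0,0),\qquad m=(0,1,0),\qquad v=(\tfrac12,0,1).
\]
For a primitive lattice vector $e$, let $Z(e)=Z\cup(T^2\times D^2)$, with $\partial D^2$ glued to $e$. Then $M_n=Z(m+n\ell)$.

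Translation in $t$ has period $2$, and $y$ is $h$-invariant. Hence $(z,t)\mapsto(z,t+2y(z))$ is a well-defined diffeomorphism of $Z$. It fixes $\ell$ and $v$, and it sends $m+\ell$ to $(1,1,2)=m+2v$. Thus
\begin{equation}\label{shear}
M_1\cong Z(m+2v),\quad\text{by a diffeomorphism preserving the loop }v.
\end{equation}

\subsection*{Step 3: surgery on $v$ gives the standard sphere}
For $k\in\Z$, write the points of $\partial Z$ as $\alpha v+\beta(m+kv)+\xi\ell$, with $\alpha,\beta,\xi\in\R/\Z$. In these coordinates,
\[
Z(m+kv)=Z\cup(S^1_\alpha\times D^2\times S^1_\xi),\qquad\partial D^2=S^1_\beta .
\]
Divide $S^1_\xi$ into two arcs $I_1,I_2$. Then $S^1_\alpha\times D^2\times I_1$ is a tubular neighborhood of a loop isotopic to $v$. Let $\Sigma^{(k)}$ be the result of the surgery that replaces it by $B^2\times\partial(D^2\times I_1)$, where $\partial B^2=S^1_\alpha$. Regrouping the pieces gives
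\[
\Sigma^{(k)}=Z_k\cup(S^2\times D^2),
\]
where
\[
Z_k=Z\cup(B^2\times S^1_\beta\times I_1),\qquad S^2=(B^2\times\partial I_1)\cup(S^1_\alpha\times I_2).
\]

The point with coordinates $(\alpha,\beta,\xi)$ for the parameter $k$ has coordinates $(\alpha+k\beta,\beta,\xi)$ for the parameter $0$. So the identity of $Z$ extends to a diffeomorphism $Z_k\to Z_0$ by
\[
(\zeta,\beta,\xi)\mapsto(e^{2\pi ik\beta}\zeta,\beta,\xi),\qquad \zeta\in B^2.
\]
On the boundary $S^2\times S^1_\beta$, this diffeomorphism rotates $S^2$ about its axis through the angle $2\pi k\beta$. For $k=2$, this loop of rotations is null-homotopic in $SO(3)$, so the diffeomorphism extends over $S^2\times D^2$. Hence $\Sigma^{(2)}\cong\Sigma^{(0)}$.

The manifold $\Sigma^{(0)}$ is obtained from $M_0\cong S^1\times S^3$ by surgery on $v$, which generates $\pi_1M_0$. This loop is isotopic to $S^1\times\mathrm{pt}$, and surgery on it with either framing gives $S^4$.

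Define $J\subset\Sigma^{(2)}\cong S^4$ to be the belt sphere $0\times\partial(D^2\times I_1)$ of the surgery. By \eqref{shear}, $M(J)\cong M_1$, and the meridian of $J$ is $v$. By \eqref{three},
\[
|\deg(J)|=\delta(E_J)=3 .
\]

\subsection*{Step 4: the group}
The group of $J$ is $\pi_1M_1$. It is generated by $v$ and the subgroup $\pi_1Y_1$. In that subgroup $m=\ell^{-1}$, so it is generated by $a$ and $b$. Conjugation by $m^{\pm1}$ acts on words in $a,b$ as $\varphi_*$.

The element $v^2\ell^{-1}=(0,0,2)$ is an orbit of the circle action on $M_1$ given by translation in $t$, so it is central. Now impose $v^4=1$. Since $v$ and $\ell$ commute, $m^2=\ell^{-2}=(v^2\ell^{-1})^2$ becomes central. By \eqref{mono},
\[
a=\varphi_*^2(a)=ab\cdot bab,
\]
so $a=b^{-3}$. The image of $\pi_1Y_1$ is therefore abelian, and conjugation by $m$ acts trivially on it. Then \eqref{mono} gives $ab=a$ and $bab=b$, so $a=b=1$. The quotient is generated by $v$. It is $\Z/4$ because $v$ generates $H_1(M_1)=\Z$. This proves Theorem \ref{C}.\qed

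\medskip
The 2- and 4-fold cyclic branched covers of $J$ are thus simply connected. They have Euler characteristic $2$, so they are homotopy spheres. Consequently,
\begin{equation}\label{covers}
\text{the cyclic covers of $E_J$ of degrees $1$, $2$ and $4$ are tubes.}
\end{equation}

\section{Topological triviality}

From now on, $E$ denotes $E_J$ with either orientation, viewed as a tube. If $\gamma\subset X$ is a framed loop with $\gamma^4=1$ in $\pi_1X$, then Theorem \ref{C} and van Kampen's theorem show that
\begin{equation}\label{pi}
\text{the collapse map $X(\gamma,E)\to X$ is an isomorphism on $\pi_1$.}
\end{equation}

We use two standard results.
\begin{itemize}
\item $\operatorname{Wh}(\Z/4)=0$, and the oriented surgery group $L^s_5(\Z[\Z/4])$ is zero \cite{Wall,HT}.
\item A compact 5-dimensional topological $s$-cobordism that is a product along the boundary and has virtually polycyclic fundamental group is a product, extending the given product structure \cite[\S7.1]{FQ}.
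\end{itemize}

\begin{proposition}\label{top}
Let $X$ be a compact connected oriented 4-manifold whose fundamental group $G$ is finite or virtually cyclic. Let $\gamma$ be a framed interior loop with $\gamma^4=1$. Then $X(\gamma,E)$ is homeomorphic to $X$ relative to the boundary.
\end{proposition}

\begin{proof}
Put $\Lambda=\Z[\Z/4]$, and map it to $\Z[G]$ by sending the generator to $\gamma$. Let $f_0\colon E\to U$ and $f\colon X(\gamma,E)\to X$ be the collapse maps. By \eqref{covers}, $f_0$ is a $\Lambda$-homology equivalence. By excision, the kernel chain complex of $f$ over $\Z[G]$ is induced from that of $f_0$ over $\Lambda$. Together with \eqref{pi} and $\operatorname{Wh}(\Z/4)=0$, this shows that $f$ is a simple homotopy equivalence.

The integral homology equivalence $f_0$ induces an isomorphism on relative $KO$-theory. It is therefore covered by a map of stable normal bundles that extends the identity over $S$, and it becomes a degree one normal map. Since $U/\partial U\simeq S^3\vee S^4$, its topological normal invariant lies in
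\[
[U/\partial U,\mathrm{G/TOP}]=\pi_3(\mathrm{G/TOP})\oplus\pi_4(\mathrm{G/TOP})=0\oplus\Z .
\]
This group is detected by the difference of signatures, which is zero. So there is a normal bordism $\mathcal F_0\colon\mathcal W_0\to U\times[0,1]$, relative to $S$, from $f_0$ to the identity.

The map $\mathcal F_0$ is a $\Lambda$-homology equivalence on the boundary. Its quadratic kernel with $\Lambda$ coefficients \cite{Ran} is therefore a 5-dimensional quadratic Poincar\'e complex. This defines an element of $L_5^s(\Lambda)=0$.

Extend $\mathcal F_0$ by the identity over $(X\setminus\operatorname{int}U)\times[0,1]$, obtaining a normal bordism $\mathcal F$ from $f$ to $\mathrm{id}_X$. The identity part contributes nothing to the quadratic kernel. So the surgery obstruction of $\mathcal F$ is the image of the preceding element under $L^s_5(\Lambda)\to L_5^s(\Z[G])$, and it vanishes. Five-dimensional surgery turns $\mathcal F$ into an $s$-cobordism relative to the boundary, and this $s$-cobordism is a product.
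\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

Let $X$ be a closed connected orientable 4-manifold, and let $d\ge1$. For a subgroup $H\le\pi_1X$, let $N_H$ be the corresponding cover. Define
\[
\cD_d(X)=\sum\delta(N_H,w),
\]
where the sum runs over both orientations of $X$, all subgroups $H$ of index $d$, and all $w\in H^1(N_H;\Z/2)$. This finite sum is a diffeomorphism invariant. By Proposition \ref{tube}, it is unchanged by connected sum with a homotopy sphere.

If $\mu\subset X$ is a loop, let $\cD_d(X,\mu)$ be the part of the sum in which $w$ vanishes on every component of the preimage of $\mu$. It depends only on $X$ and the unoriented free homotopy class of $\mu$.

Let $\gamma$ be a loop with $\gamma^4=1$. Say that $(H,w)$ \emph{detects} $\gamma$ if $(N_H,w)$ is admissible and $\gamma$ has a closed lift of degree one to $N_H$ on which $w$ is nonzero.

\begin{lemma}\label{grow}
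Suppose that $(H,w)$ has index $d$ and detects $\gamma$. Put $X'=X(\gamma,E)$, using any framing. Then $\cD_d(X')>\cD_d(X)$. If $(H,w)$ occurs in $\cD_d(X,\mu)$, then also $\cD_d(X',\mu)>\cD_d(X,\mu)$. Under the isomorphism \eqref{pi}, the same pair $(H,w)$ detects every loop in $X'$ in the conjugacy class of $\gamma$.
\end{lemma}

\begin{proof}
By \eqref{pi}, the sums for $X$ and $X'$ have the same index set. In any finite cover of $X$, each component of the preimage of $\gamma$ has degree $1$, $2$ or $4$. The corresponding cover of $X'$ is obtained by replacing a neighborhood of each component with the cyclic cover of $E$ of that degree. These covers are tubes, by \eqref{covers}.

By Proposition \ref{tube}, each term of the sum is multiplied by a positive integer. In particular, admissibility is preserved. The term of $(H,w)$ is positive by Lemma \ref{basic}, and its multiplier is divisible by $\delta(E)=3$.
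\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{A detecting pair in case} (i).
Let $G=\pi_1M(K)$ be the knot group, let $\mu$ be a meridian, and let $\gamma\in G'$ have order $4$. Since $G'$ is finite, $z=\mu^n$ is central for some $n\ge1$. The subgroup
\[
H=\langle z\rangle\times\langle\gamma\rangle\cong\Z\times\Z/4
\]
has finite index $d$. Let $w$ be the reduction mod $2$ of the projection $H\to\Z/4$.

The manifold $N_H$ is spin, and its signature and Euler characteristic are zero, because the same is true of $M(K)$. A central element of $H$ acts on $\R_w$ by $-1$, so $H^0(N_H;\R_w)=H^1(N_H;\R_w)=0$. Duality and the Euler characteristic then give $H^*(N_H;\R_w)=0$. By Lemma \ref{exist}, $(H,w)$ detects $\gamma$.

The image of $H$ in $G/G'=\Z$ is $n\Z$, and $\mu^n$ is central. So every component of the preimage of $\mu$ has degree $n$ and represents $z$. Since $w(z)=0$, the pair $(H,w)$ occurs in $\cD_d(M(K),\mu)$.

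\smallskip
\emph{A detecting pair in case} (ii).
Write $K=L\#L'$, where $L$ is the $k$-twist-spun trefoil. By \cite{Zee}, $\mu^k$ is central in the group of $L$, and the commutator subgroup is the fundamental group of the $k$-fold branched cover of the trefoil. For $k=3,4,5$, this is the quaternion, binary tetrahedral or binary icosahedral group. Each has an element of order $4$. So the preceding construction applies to $L$ with $n=k$.

We have $M(K)=M(L)(\mu,E_{L'})$. Pull the cover $N_H$ and its $\Z/4$-class back along the collapse map. The new cover is obtained from $N_H$ by inserting $k$-fold cyclic covers of $E_{L'}$, and $w$ is trivial on them. Since $k$ is a prime power, they are real homology circles by \eqref{pp}. So the twisted cohomology still vanishes. The cover is spin with signature zero, because it covers $M(K)$. By Lemma \ref{exist}, the pulled-back pair detects $\gamma$. It also occurs in $\cD_d(M(K),\mu)$.

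\smallskip
\emph{The knots.}
Represent $\gamma$ by a loop in $E_K$. This loop is unknotted in $S^4$. For a suitable framing, the complement of its neighborhood in $S^4$ is thus $D^2\times S^2$ with the standard boundary identification. Hence
\[
S^4(\gamma,E_J)=(D^2\times S^2)\cup E_J=S^4 .
\]
Let $K_1$ be the image of $K$ in this standard 4-sphere. Its exterior is $E_K(\gamma,E_J)$, and \eqref{pi} identifies its group with that of $K$. Repeat the operation, each time using a loop in the class $\gamma$, to obtain $K_2,K_3,\dots$. In case (ii), perform the operations on $L$, so that $K_r=L_r\#L'$.

In case (i), Proposition \ref{top} gives a homeomorphism $E_{K_{r+1}}\to E_{K_r}$ relative to the boundary. In case (ii), apply it to the exteriors of the $L_r$ and extend by the identity over $E_{L'}$. Extending over the knot neighborhoods gives an orientation-preserving homeomorphism $(S^4,K_{r+1})\to(S^4,K_r)$. Every orientation-preserving homeomorphism of $S^4$ is isotopic to the identity, by the stable homeomorphism theorem \cite[\S8.1]{FQ} and the Alexander trick. This proves (1), and it shows that the $M(K_r)$ are homeomorphic.

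By Lemma \ref{grow}, both $\cD_d(M(K_r))$ and $\cD_d(M(K_r),\mu)$ are strictly increasing in $r$. The first sequence proves (3).

The number $\cD_d(M(K),\mu)$ is an invariant of the knot exterior. Indeed, every diffeomorphism of $S^1\times S^2$ extends over $U$ and preserves the meridian up to homotopy and inversion.

Now let $Q$ have infinite cyclic group. All its cyclic branched covers are homotopy spheres, so all finite cyclic covers of $E_Q$ are tubes. The collapse map
\[
M(K_r\#Q)=M(K_r)(\mu,E_Q)\to M(K_r)
\]
is an isomorphism on $\pi_1$. In each term of $\cD_d(\,\cdot\,,\mu)$, the covers of $E_Q$ are inserted along loops on which $w$ vanishes. By Proposition \ref{tube},
\[
\cD_d(M(K_r\#Q),\mu)=\cD_d(M(K_r),\mu).
\]
This proves (2).
\end{proof}

\begin{example}
For the 3-twist-spun trefoil, $G=Q_8\rtimes\Z$, and $H=\langle\mu^3,\gamma\rangle$ has index $6$. The cover $N_H$ is locally isometric to $\R\times S^3$, so $\delta(N_H,w)=1$. The preimage of $\gamma$ has two components of degree one, on which $w\neq0$. It also has two components of degree two, which represent $\gamma^2$. The corresponding cover of $M(K_r)$ therefore has $\delta=9^r$.
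\end{example}

\begin{proof}[Proof of Theorem \ref{B}]
A prime orientable 3-manifold with infinite fundamental group has torsion-free fundamental group. So $Y=Y'\#Y''$, where $\pi_1Y'$ is finite and has an element $\gamma$ of order $4$. Let $V\subset Y\times[0,1]$ be the product of the punctured $Y'$ with the interval. Define $W_r$ by inserting $E$ successively along $r$ loops in the class $\gamma$, all within this piece. Proposition \ref{top}, applied to $V$ and its successive modifications, shows that $W_r$ is homeomorphic to $Y\times[0,1]$ relative to the boundary.

Let $H_0$ be the preimage of $\langle\gamma\rangle$ under the retraction $\pi_1Y\to\pi_1Y'$. Then $H=\Z\times H_0$ has finite index $d$ in $\pi_1(S^1\times Y)$. Define $H\to\Z/4$ by using the retraction on $H_0$ and sending the generator of $\Z$ to $1$. Let $w$ be its reduction mod $2$.

The cover $N_H$ is the product of a circle and an orientable 3-manifold, so it is spin with signature zero. Since $w$ is nonzero on the circle, the K\"unneth formula gives $H^*(N_H;\R_w)=0$. By Lemma \ref{exist}, $(H,w)$ detects $\gamma$. By Lemma \ref{grow}, $\cD_d$ is strictly increasing on the manifolds obtained by identifying the ends of $W_r$. Since $\cD_d$ ignores homotopy sphere summands, this proves the closed case.

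The double $DW_r$ is obtained from $S^1\times Y$ by inserting $r$ copies of $E$ and $r$ copies of its mirror image, along loops in the class $\gamma$. In particular, $DW_{r+1}$ is obtained from $DW_r$ by two such insertions. So $\cD_d(DW_r)$ is also strictly increasing. Any diffeomorphism $W_r\#\Sigma\to W_{r'}\#\Sigma'$ doubles to a diffeomorphism
\[
DW_r\#\Sigma\#(-\Sigma)\to DW_{r'}\#\Sigma'\#(-\Sigma').
\]
Hence $\cD_d(DW_r)=\cD_d(DW_{r'})$, and $r=r'$.
\end{proof}

The method needs torsion of order four in the fundamental group. It gives no conclusion about the unknot, $S^1\times S^3$, or $S^4$ itself.

\end{document}
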